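\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\dO}{\partial\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\capa}{cap}

\title[Entire blow-up for the Liouville equation]{Entire blow-up and maximal solutions for the Liouville equation in multiply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

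\begin{document}

\begin{abstract}
We describe the solutions of
\[
\begin{cases}-\Delta u=\lambda V(x)e^u&\text{in }\Omega\subset\R^2,\\ u=0&\text{on }\dO,\end{cases}
\]
whose mass $\lambda\int_\Omega Ve^u$ diverges, which is the third alternative in the theorem of Nagasaki and Suzuki. The normalised mass always concentrates on finitely many analytic curves, which are trajectories of a holomorphic quadratic differential. The mass is $O(\log\frac1\lambda)$, and below an explicit threshold it stays close to $8\pi\N$, although the number of bubbles is unbounded. We deduce that solutions with mass of order $\log\frac1\lambda$ exist in every smooth multiply connected domain and for every small $\lambda$. Kowalczyk, Pistoia and Vaira had constructed them in doubly connected domains, along a sequence of values of $\lambda$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^2$ be a smooth bounded domain and let $V$ be smooth and positive on $\Ob$. The behaviour as $\lambda\to0^+$ of the classical solutions of
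\begin{equation}\label{P}
\begin{cases}-\Delta u=\lambda V(x)e^u&\text{in }\Omega,\\ u=0&\text{on }\dO,\end{cases}
\end{equation}
is governed by their \emph{mass} $\rho:=\lambda\int_\Omega Ve^u$. For $V\equiv1$, Nagasaki and Suzuki \cite{NS} proved that along subsequences one of three alternatives holds: $\rho\to0$ and $u\to0$; or $\rho\to8\pi n$ and $u$ blows up at $n$ points; or $\rho\to+\infty$ and $u\to+\infty$ everywhere in $\Omega$.

The second alternative is well understood. We refer to \cite{BM,LS,Li,MW} for the blow-up analysis and to \cite{BP,EGP,dPKM} for the construction of solutions. In particular, del Pino, Kowalczyk and Musso \cite{dPKM} showed that every $n$ occurs if $\Omega$ is multiply connected.

Much less is known about the third alternative, called \emph{entire blow-up}. It does not occur in simply connected domains, as shown by Battaglia \cite{Ba}; see \cite{HWZ,CLPZ} for recent extensions to Moser-Trudinger nonlinearities. In multiply connected domains it follows from \cite{dPKM} by a diagonal argument, which gives neither the shape of the solutions nor the growth of their mass. In an annulus there are radial solutions which concentrate on a circle, with mass of order $\log\frac1\lambda$, see \cite{NS2,GG}. The closest result to ours is due to Kowalczyk, Pistoia and Vaira \cite{KPV}. For $V\equiv1$ and $\Omega$ doubly connected, they constructed along a sequence $\lambda_k\to0$ what they call \emph{maximal solutions}: the mass is of order $\log\frac1{\lambda_k}$, and $u_k/\log\frac1{\lambda_k}$ tends to a function which is harmonic off a closed curve, constant on it, and has equal slopes on its two sides.

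This leaves two questions, which to our knowledge have remained open. What does an \emph{arbitrary} sequence with diverging mass look like? And do maximal solutions exist in \emph{every} multiply connected domain? The aim of this paper is to answer both.

\medskip
We denote by $\Gamma_0,\dots,\Gamma_g$ the components of $\dO$, where $\Gamma_0$ is the outer one. We identify $\R^2$ with $\CC$ and write
\[
L:=\log\tfrac1\lambda .
\]

\begin{defn}\label{def}
A \emph{profile} is a Lipschitz function $w$ on $\Ob$, of class $C^1$ near $\dO$ and vanishing on $\dO$, such that $-\Delta w$ is a probability measure on $\Omega$ and $4w_z^2$ agrees almost everywhere with a holomorphic function $\phi$. We denote by $\Sigma$ the support of $\Delta w$ and by $Z$ the zero set of $\phi$.
\end{defn}

By Proposition \ref{structure} below, $Z$ is finite and $\Sigma$ is a compact subset of $\Omega$ made of finitely many analytic arcs. On each arc $w$ is constant, and it decreases with the same slope $|\phi|^{1/2}$ on both sides.

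\begin{remark}\label{examples}
Let $\emptyset\ne I\subset\{1,\dots,g\}$ and let $\omega_I$ be the harmonic function equal to $1$ on $\Gamma_i$ for $i\in I$ and to $-1$ on the rest of $\dO$. Set
\[
H_I:=1-|\omega_I|,\qquad c_I:=\int_\Omega|\nabla\omega_I|^2 .
\]
The positive measure $-\Delta H_I$ is supported in $\{H_I=1\}$, so it has mass $c_I$. Hence $H_I/c_I$ is a profile.
\end{remark}

\begin{thm}\label{thmA}
Let $u_k$ solve \eqref{P} with $\lambda=\lambda_k>0$, and suppose that $\rho_k\to+\infty$. Then $g\geq1$, $\lambda_k\to0$ and, along a subsequence, there is a profile $w$ such that:
\begin{enumerate}[(i)]
\item $u_k/\rho_k\to w$ in $W^{1,p}_0(\Omega)$ for $p<2$ and in $C^1_{loc}(\Ob\setminus(\Sigma\cup Z))$, and
\[
\rho_k^{-1}\lambda_kVe^{u_k}\,dx\rightharpoonup2|\phi|^{1/2}\,\mathcal H^1|_\Sigma\,;
\]
\item $\tau:=\lim_k\rho_k(\max w)/L_k$ exists and belongs to $[0,1]$;
\item if $\tau<1$, then $\dist(\rho_k,8\pi\N)\to0$;
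\item maximum points $x_k$ of $u_k$ converge to some $x_\infty\in\Sigma\cup Z$, and
\[
\|u_k\|_{L^\infty(\Omega)}=2L_k-\rho_kw(x_\infty)+o(L_k).
\]
\end{enumerate}
\end{thm}

For $g\geq1$ the threshold in (ii) is controlled by two conformal invariants. If a ring domain $A$ is conformal to $\{1<|z|<R\}$, let $\capa A:=2\pi/\log R$. We set
\[
c_-:=\min_Ic_I,\qquad c_+:=\inf\sum_{i=0}^g\capa A_i ,
\]
where the infimum is over pairwise disjoint ring domains $A_i\subset\Omega$ whose core curves are freely homotopic to $\Gamma_i$. We shall see that $c_-\leq1/\max w\leq c_+$ for every profile.

By (iii), solutions whose mass is large and far from $8\pi\N$ must reach the threshold. Such solutions can be found by topological methods, and this leads to our existence results.

\begin{thm}\label{thmB}
Let $g\geq1$ and let $\bar\rho(\lambda)$ be the largest mass of a solution of \eqref{P}. Then
\[
c_-\leq\liminf_{\lambda\to0}\frac{\bar\rho(\lambda)}{\log\frac1\lambda}\leq\limsup_{\lambda\to0}\frac{\bar\rho(\lambda)}{\log\frac1\lambda}\leq c_+ .
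\]
If $g\geq2$, then \eqref{P} has at least $\big(\frac{c_-}{8\pi}-o(1)\big)\log\frac1\lambda$ solutions as $\lambda\to0$.
\end{thm}

\begin{thm}\label{thmC}
Let $g\geq1$. There are a set $I$ with $c_I=c_-$, a sequence $\lambda_k\to0$ and solutions $u_k$ of \eqref{P} such that $\rho_k/L_k\to c_-$ and $u_k/L_k\to H_I$, in $H^1_0(\Omega)$ and in $C^1$ on compact subsets of $\Ob\setminus(\{\omega_I=0\}\cup\{\nabla\omega_I=0\})$.
\end{thm}

Theorem \ref{thmC} extends the existence result of \cite{KPV} to any connectivity and any weight. In the doubly connected case we obtain more.

\begin{cor}\label{cor}
Let $\Omega$ be conformal to $\{1<|z|<R\}$, and set $c:=8\pi/\log R$, $H:=H_{\{1\}}$. Every sequence of solutions with $\rho_k\to+\infty$ satisfies
\[
\frac{u_k}{\rho_k}\to\frac Hc\ \text{ in }C^1_{loc}(\Ob\setminus\{H=1\}),\qquad\|u_k\|_{L^\infty(\Omega)}=2L_k-\frac{\rho_k}c+o(L_k).
\]
Moreover $\bar\rho(\lambda)/L\to c$ as $\lambda\to0$, and the solutions $u_\lambda$ of largest mass satisfy $u_\lambda/L\to H$ uniformly on $\Ob$.
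\end{cor}

\begin{remark}
For $g\geq2$ there are several profiles. We do not decide whether each of them is attained, nor whether $\bar\rho(\lambda)/L$ converges. The condition $\tau<1$ in Theorem \ref{thmA}(iii) cannot be removed, since the solutions in Theorem \ref{thmC} will have mass in $4\pi+8\pi\N$.
\end{remark}

Our starting point is the argument by which Romani \cite{R}, building on \cite{BM,RW}, proves a-priori bounds for the $N$-Laplacian. One rescales around a peak and reads its mass from the classification of entire solutions. Then one bounds the solution from below by the potential of the concentrated mass, and confronts this with the integrability of $e^u$. In \cite{R} there are finitely many peaks and the outcome is a contradiction. We run this scheme with an unbounded number of peaks. The comparison with the potential gives (ii) when applied to the whole limit measure and (iv) when applied to one peak, while (iii) comes from adding up the masses of the peaks. The new tool which allows this is the growth estimate of Lemma \ref{growth}.

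Other ingredients are borrowed as well. Holomorphic Hopf differentials arise from a diverging number of Ginzburg-Landau vortices in the work of Sandier and Serfaty \cite{SS}, and the local structure of such limits is studied in \cite{Ro,MR}. The symmetrised Poho\v{z}aev identity is used in \cite{OS}. Our min-max scheme is a quantitative form of the barycentre method \cite{Dj}, with trigonometric moments as in \cite{BaM}.

\medskip
Section \ref{S2} gathers known results and proves the growth estimate. In Section \ref{S3} we find the profile and study it, and in Section \ref{S4} we complete the proof of Theorem \ref{thmA}. The existence results are proved in Section \ref{S5}. Section \ref{S6} treats more general nonlinearities.

\section{Preliminary estimates}\label{S2}

We write $d(x):=\dist(x,\dO)$ and $\Omega_\delta:=\{x\in\Ob\,|\,d(x)\leq\delta\}$. The letter $G$ stands both for the Dirichlet Green function of $-\Delta$ and for the associated operator. We first recall three groups of known results.

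\begin{lem}[\cite{dFLN,MW}]\label{boundary}
There are $\delta,c>0$, depending only on $\Omega$ and $V$, such that the following holds. If $f\in C^1([0,\infty))$ is positive, $-\Delta u=Vf(u)$ in $\Omega$ and $u=0$ on $\dO$, then $|\{u\geq u(x)\}|\geq c$ for all $x\in\Omega_\delta$. In particular, solutions of \eqref{P} satisfy
\begin{equation}\label{bdry}
\lambda e^u\leq C\rho\quad\text{in }\Omega_\delta .
\end{equation}
\end{lem}

This comes from the moving-planes method after an inversion in a small exterior tangent disc. The inversion makes the boundary locally strictly convex and the weight decreasing in the outer directions.

\begin{lem}\label{known}
\begin{enumerate}[(a)]
\item {\rm(\cite{CL1})} If $-\Delta U=ae^U$ in $\R^2$ for a constant $a>0$ and $\int e^U<\infty$, then $\int ae^U=8\pi$.
\item {\rm(\cite{BM})} If $\lambda$ ranges in a compact subset of $(0,\infty)$, the solutions of \eqref{P} are bounded in $L^\infty_{loc}(\Omega)$.
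\end{enumerate}
\end{lem}

For $u\in H^1_0(\Omega)$ and $\rho>0$ let
\[
\sigma[u]:=\frac{Ve^u}{\int_\Omega Ve^u},\quad T_\rho(u):=u-\rho\,G\sigma[u],\quad J_\rho(u):=\frac12\int_\Omega|\nabla u|^2-\rho\log\int_\Omega Ve^u .
\]
The zeros of $T_\rho$ are the critical points of $J_\rho$. They are exactly the solutions of \eqref{P} with mass $\rho$, the parameter being $\lambda=\rho/\int_\Omega Ve^u$.

\begin{lem}\label{MF}
Let $g\geq1$, $n\in\N=\{0,1,\dots\}$ and $8\pi n<\rho<8\pi(n+1)$.
\begin{enumerate}[(a)]
\item {\rm(\cite{Li,MW,CLin,MMT})} The zeros of $T_\rho$ form a compact subset of $C^1_0(\Ob)$, with total Leray-Schauder degree $\binom{n+g-1}n$.
\item {\rm(\cite{CL2,Dj})} If $J_\rho(u_j)\to-\infty$, every weak limit of $\sigma[u_j]\,dx$ is supported in at most $n$ points of $\Ob$.
\item {\rm(\cite{Lu}, with the compactness in \cite{Li,MW})} If $J_\rho$ has no critical value in $[a,b]$, then $\{J_\rho\leq a\}$ is a deformation retract of $\{J_\rho\leq b\}$.
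\end{enumerate}
\end{lem}

Statement (b) is a consequence of the improved Moser-Trudinger inequality. It is usually given on closed surfaces, and our version follows by extending $u_j$ by zero to a flat torus.

\medskip
Now let $u$ solve \eqref{P}. We set $\nu:=\lambda Ve^u\chi_\Omega\,dx$ and $m(x,r):=\nu(B_r(x))$, and we denote by $\bar u(x,r)$ the mean of $u$ on $\partial B_r(x)$, with $\bar u(x,0)=u(x)$. Then
\begin{equation}\label{mean}
\bar u(x,r)=\bar u(x,R)+\frac1{2\pi}\int_r^R\frac{m(x,t)}t\,dt,\qquad0\leq r<R<d(x).
\end{equation}
For a disc $B\subset\Omega$, the function $h_B(y):=u(y)+\frac1{2\pi}\int_B\log|y-z|\,d\nu(z)$ is harmonic in $B$. Let $X\in C^1_c(B,\R^2)$. We insert this decomposition of $u$ in the identity $\int\ddiv(\lambda Ve^uX)=0$ and symmetrise the double integral, obtaining
\begin{equation}\label{Poh}
\frac1{4\pi}\iint_{B\times B}K_X\,d\nu\,d\nu=\int_B\big(\ddiv X+X\cdot\nabla(\log V+h_B)\big)\,d\nu,
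\end{equation}
where $K_X(y,z):=(X(y)-X(z))\cdot(y-z)/|y-z|^2$. We fix a smooth cut-off $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{lem}\label{growth}
There are absolute constants $C_0\geq1$ and $\alpha\in(0,\frac12)$ with the following property. Let $\delta>0$ and $d(x)\geq\delta/2$. For $r\leq\delta/16$ put $m:=m(x,r)$ and $T:=\int_1^\infty(m(x,tr)-m)\,t^{-2}dt$. Then
\begin{equation}\label{loc}
|m^2-8\pi m|\leq C_0(1+m+T)\,T+Cr(1+\rho)(m+T).
\end{equation}
Moreover,
\begin{equation}\label{Morrey}
m(x,r)\leq C(1+\rho\,r^\alpha)\qquad\text{for all }r>0.
\end{equation}
Here $C$ depends only on $\Omega$, $V$ and $\delta$.
\end{lem}

\begin{proof}
We use \eqref{Poh} with $B=B_{4r}(x)$ and $X(y)=\chi(|y-x|/r)(y-x)$. Both $K_X$ and $\ddiv X$ are bounded by an absolute constant, and they equal $1$ and $2$ respectively when the points lie in $B_r(x)$. Since $m(x,4r)-m\leq4T$, we find
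\[
\iint K_X\,d\nu\,d\nu=m^2+O\big((m+T)T\big),\qquad\int\ddiv X\,d\nu=2m+O(T),
\]
with absolute constants. For $y\in B_{2r}(x)$ the gradient in $y$ of the regular part of $G$ is bounded, so Green's representation formula gives
\[
r|\nabla h_B(y)|\leq Cr\rho+\frac r\pi\int_{\{|z-x|\geq r\}}\frac{d\nu(z)}{|z-x|}=Cr\rho+\frac T\pi .
\]
As $|X|\leq2r$, this proves \eqref{loc}.

Let $\alpha:=1/(8C_0)$. Given $r_1>0$, choose $r\geq r_1$ maximising $m(x,r)r^{-\alpha}$. If $r>\delta/16$, the maximum is at most $C\rho$. Otherwise we use $m(x,tr)\leq t^\alpha m$ for $t\geq1$, which gives $T\leq2\alpha m\leq m$. Then \eqref{loc} yields $m^2\leq\frac12m^2+C(1+r\rho)m$, that is, $m\leq C(1+r\rho)$. In both cases $m(x,r_1)r_1^{-\alpha}\leq C(r_1^{-\alpha}+\rho)$, which is \eqref{Morrey}.
\end{proof}

\section{The limit profile}\label{S3}

In this section and the next, $(u_k)_k$ is as in Theorem \ref{thmA} and $w_k:=u_k/\rho_k$. We pass to subsequences without relabelling.

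\begin{prop}\label{limit}
There is a profile $w$ such that $w_k\to w$ in $W^{1,p}_0(\Omega)$ for $p<2$ and in $C^1(\Omega_{\delta/2})$. Moreover,
\begin{equation}\label{Jensen}
\liminf_{k\to\infty}L_k/\rho_k\geq\max w>0 .
\end{equation}
\end{prop}

\begin{proof}
The measures $-\Delta w_k$ are probabilities, so $w_k\to w$ in $W^{1,p}_0(\Omega)$ for $p<2$. By \eqref{bdry} their densities are bounded in $\Omega_\delta$. Hence $w_k\to w$ in $C^1(\Omega_{\delta/2})$, no mass escapes to $\dO$, and $-\Delta w$ is a probability measure.

Let $P_k:=\lambda_kVe^{u_k}$ and $Q_k:=(u_k)_{zz}-\frac12(u_k)_z^2$. From $(u_k)_{z\bar z}=-P_k/4$ we get
\begin{equation}\label{dbar}
(Q_k)_{\bar z}=-\frac{V_z}{4V}\,P_k .
\end{equation}
Thus $Q_k=\Phi_k+E_k$, where $\Phi_k$ is holomorphic and $E_k$ is the Cauchy transform of the right-hand side, so that $\|E_k\|_{L^1(\Omega)}\leq C\rho_k$. On a compact set $K\subset\Omega$, the weak $(1,1)$ Calder\'on-Zygmund estimate gives $\int_K|(u_k)_{zz}|^{1/2}\leq C\rho_k^{1/2}$. Since $\nabla w_k\to\nabla w$ in $L^1$, we infer
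\[
\rho_k^{-2}\Phi_k=\rho_k^{-2}\big((u_k)_{zz}-E_k\big)-\tfrac12(w_k)_z^2\longrightarrow-\tfrac12w_z^2\quad\text{in }L^{1/2}_{loc}(\Omega).
\]
For holomorphic functions this convergence is locally uniform, because the square root of their modulus is subharmonic. So $\phi:=4w_z^2$ is holomorphic. As $|\nabla w|^2=|\phi|$, the function $w$ is Lipschitz, and it is a profile.

Finally, for any disc $B\subset\Omega$, Jensen's inequality gives
\[
\rho_k\geq\lambda_k(\min V)\,|B|\exp\Big(\frac{\rho_k}{|B|}\int_Bw_k\Big).
\]
Taking logarithms, $\liminf L_k/\rho_k\geq\frac1{|B|}\int_Bw$. We obtain \eqref{Jensen} by shrinking $B$ to a maximum point of $w$.
\end{proof}

\begin{prop}\label{structure}
Let $w$ be a profile. Then $Z$ is finite, $\Sigma$ is a compact subset of $\Omega$ consisting of finitely many analytic arcs on each of which $w$ is constant, and $-\Delta w=2|\phi|^{1/2}\mathcal H^1|_\Sigma$. The set $\{w=\max w\}$ lies in $\Sigma$ and contains a Jordan curve surrounding at least one $\Gamma_i$ with $i\geq1$. In particular $g\geq1$.
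\end{prop}

\begin{proof}
By Hopf's lemma $|\phi|=|\nabla w|^2$ is bounded away from zero near $\dO$, so $Z$ is finite. Let $p\in\Omega$ and let $q\geq0$ be the order of vanishing of $\phi$ at $p$. There is a holomorphic coordinate $\xi$ centred at $p$ in which $\phi\,dz^2=(d\xi^{(q+2)/2})^2$, see \cite[\S6]{St}. The $q+2$ rays $\{\operatorname{Re}\xi^{(q+2)/2}=0\}$ divide a small disc into sectors. On each sector, a branch $\zeta=s+it$ of $\xi^{(q+2)/2}$ is a conformal map onto a half-disc in $\{s>0\}$.

In this coordinate $(w_s-iw_t)^2=1$ almost everywhere. So $w$ depends only on $s$, and $|w_s|=1$. It is concave in $s$, being superharmonic, hence it has at most one corner. After shrinking the disc, we have $w=w(p)+s$ or $w=w(p)-s$ in each sector.

Two adjacent sectors cannot both have the sign $+$, again by superharmonicity. If their signs differ, $w$ is harmonic across the common ray. If both signs are $-$, then $w$ has a corner along the ray, and there $-\Delta w=2|\phi|^{1/2}\mathcal H^1$. There is no atom at $p$, since $w$ is bounded. Near $\dO$ there are no corners, so $\Sigma$ is compact, and the first assertion follows by a finite covering.

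At a maximum point all the signs are $-$, so all the $q+2\geq2$ rays lie in $\Sigma$ and in $\{w=\max w\}$. The latter set is thus a finite graph whose vertices have degree at least two, and it contains a Jordan curve. If the interior of this curve were contained in $\Omega$, the minimum principle would make $w$ constant there, which is impossible as $Z$ is finite.
\end{proof}

\begin{prop}\label{constants}
Let $w$ be a profile and $M:=\max w$. Then
\begin{equation}\label{chain}
c_-M^2\leq\int_\Omega|\nabla w|^2\leq M\qquad\text{and}\qquad c_-\leq\frac1M\leq c_+ .
\end{equation}
If $c_-M^2=\int_\Omega|\nabla w|^2$, then $w=H_I/c_-$ for some $I$ with $c_I=c_-$.
\end{prop}

\begin{proof}
We have $\int|\nabla w|^2=\int w\,d(-\Delta w)\leq M$. Let $\gamma$ be the Jordan curve of Proposition \ref{structure}, and let $I$ index the boundary components inside it. The function equal to $1-w/M$ inside $\gamma$ and to $w/M-1$ outside is Lipschitz and agrees with $\omega_I$ on $\dO$. By the Dirichlet principle $\int|\nabla w|^2\geq c_IM^2$. Equality forces $w=MH_I$, and then $M=1/c_I$ by Remark \ref{examples}.

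It remains to show that $1/M\leq c_+$. Let $\ell_i:=\int_{\Gamma_i}|\nabla w|$, so that $\sum_i\ell_i=1$. The level curves of $w$ near $\Gamma_i$ are closed trajectories of $-\phi\,dz^2$, and they have length $\ell_i$ in the metric $|\phi|^{1/2}|dz|$. A closed trajectory of a holomorphic quadratic differential minimises this length in its free homotopy class \cite[\S17]{St}. Let $A_0,\dots,A_g$ be as in the definition of $c_+$. We map $A_i$ onto a round annulus and apply the Cauchy-Schwarz inequality on each circle, obtaining $\int_{A_i}|\phi|\geq\ell_i^2/\capa A_i$. Therefore
\[
1=\Big(\sum_i\ell_i\Big)^2\leq\Big(\sum_i\capa A_i\Big)\int_\Omega|\nabla w|^2\leq M\sum_i\capa A_i .\qedhere
\]
\end{proof}

\section{Blow-up analysis inside the domain}\label{S4}

By \eqref{Jensen} we have $L_k\to+\infty$ and $\rho_k\leq CL_k$, and Theorem \ref{thmA}(ii) holds. We reduce $\delta$ so that $\Sigma\cup Z$ does not meet $\Omega_\delta$, and we set $K:=\{x\in\Omega\,|\,d(x)\geq\delta/2\}$. The index $k$ will often be omitted. We work with the two scales
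\[
r_*:=L^{-1/\alpha},\qquad s:=e^{-\sqrt L},
\]
and with the set of peaks $S_k:=\{y\in\Omega\,|\,\lambda_ke^{u_k(y)}\geq s^{-3}\}$. By \eqref{bdry}, $S_k$ does not meet $\Omega_\delta$ for large $k$.

\begin{lem}\label{meso}
Uniformly for $x\in K$, we have
\begin{gather}
\bar u_k(x,r)=\rho\,w(x)+o(L)\qquad\text{for }s^2\leq r\leq s,\label{avg}\\
\big|m(x,r)\big(m(x,r)-8\pi\big)\big|\leq C\Big(m(x,R)-m(x,r)+\frac rR\Big)\quad\text{for }r<R\leq r_*,\label{star}\\
m(x,r_*^2)\leq8\pi+o(1).\label{upper}
\end{gather}
Moreover, uniformly for $x\in\Omega$ with $\dist(x,S_k)\geq s$,
\begin{equation}\label{off}
u_k(x)=\rho\,w(x)+o(L).
\end{equation}
\end{lem}

\begin{proof}
Fix a small $r_0>0$. By \eqref{mean} and \eqref{Morrey},
\[
0\leq\bar u_k(x,r)-\bar u_k(x,r_0)\leq C(\sqrt L+\rho\,r_0^\alpha).
\]
By the trace inequality, $\bar w_k(\cdot,r_0)\to\bar w(\cdot,r_0)$ uniformly on $K$. Since $w$ is continuous and $r_0$ is arbitrary, \eqref{avg} follows.

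By \eqref{Morrey} and $\rho\leq CL$, we have $m(x,t)\leq C(1+(t/r_*)^\alpha)$. Hence, in the notation of Lemma \ref{growth}, $m\leq C$ and $T\leq m(x,R)-m(x,r)+Cr/R\leq C$. Also $r(1+\rho)\leq Cr/R$. So \eqref{star} follows from \eqref{loc}.

Next we split $[r_*^2,r_*]$ into $N:=\lfloor\sqrt{\log(1/r_*)}\rfloor$ intervals $[r,R]$ with the same ratio $R/r$. Both $N$ and this ratio tend to infinity. On one of the intervals $m(x,R)-m(x,r)\leq C/N$, and then \eqref{star} gives \eqref{upper}.

Finally, let $\dist(x,S_k)\geq s$. If $x\in K$, then $m(x,t)\leq Cs^{-3}t^2$ for $t\leq s$. Thus $u_k(x)=\bar u_k(x,s^2)+O(s)$ by \eqref{mean}, and \eqref{off} follows from \eqref{avg}. If $x\notin K$, it follows from Proposition \ref{limit}.
\end{proof}

The next lemma is the counterpart of the blow-up and comparison steps in \cite[Section 3]{R}.

\begin{lem}\label{peak}
We have $m(y,s)\geq8\pi-o(1)$ uniformly for $y\in S_k$. Furthermore, uniformly in $\Omega$,
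\begin{equation}\label{twosided}
\rho\,w-o(L)\leq u_k\leq2L-\rho\,w+o(L).
\end{equation}
\end{lem}

\begin{proof}
The lower bound in \eqref{twosided} follows from $u_k(x)\geq\bar u_k(x,s)$ and \eqref{avg} on $K$, and from Proposition \ref{limit} elsewhere. The upper bound holds outside $S_k$, because there $u_k\leq L+3\sqrt L$, while $\rho w\leq L+o(L)$. It is therefore enough to prove the two remaining estimates along a subsequence of an arbitrary sequence $y_k\in S_k$.

Let $z_k$ maximise $(s-|z-y_k|)^2e^{u_k(z)}$ on $\overline{B_s(y_k)}$, and put
\[
d_k:=s-|z_k-y_k|,\qquad M_k:=u_k(z_k)-L,\qquad\eps_k:=e^{-M_k/2}.
\]
Then $u_k(z_k)\geq u_k(y_k)$ and $(d_k/\eps_k)^2\geq s^{-1}\to\infty$. The functions $U_k(\xi):=u_k(z_k+\eps_k\xi)-u_k(z_k)$ satisfy
\[
-\Delta U_k=V(z_k+\eps_k\xi)e^{U_k},\qquad U_k(0)=0,\qquad U_k(\xi)\leq-2\log\big(1-\eps_k|\xi|/d_k\big)
\]
for $|\xi|<d_k/\eps_k$. By the Harnack inequality and elliptic estimates, they converge in $C^1_{loc}(\R^2)$ to a solution of $-\Delta U=ae^U$ with $a>0$. This solution has finite mass by \eqref{upper}. So Lemma \ref{known}(a) gives
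\begin{equation}\label{quantum}
\lim_{R\to\infty}\lim_{k\to\infty}m(z_k,R\eps_k)=8\pi .
\end{equation}
As $B_{R\eps_k}(z_k)\subset B_s(y_k)$ for large $k$, the first assertion follows.

Given $\eta\in(0,1)$, choose $R$ such that $m(z_k,R\eps_k)\geq8\pi-4\pi\eta$ for large $k$. By \eqref{mean} and \eqref{avg},
\[
L+M_k\geq\bar u_k(z_k,s)+(4-2\eta)\log\frac s{R\eps_k}=\rho\,w(y_k)+(2-\eta)M_k+o(L).
\]
Hence $(1-\eta)M_k\leq L-\rho w(y_k)+o(L)$. Since $\eta$ is arbitrary and $u_k(y_k)\leq L+M_k$, the proof is complete.
\end{proof}

\subsection{Convergence away from $\Sigma\cup Z$}
We show that no peak can be in equilibrium where $w$ is harmonic with nonzero gradient.

\begin{proof}[Proof of Theorem \ref{thmA}(i)]
Let $x_0\in\Omega\setminus(\Sigma\cup Z)$. Choose $R,a>0$ and a unit vector $e$ such that $\overline{B_{2R}(x_0)}\subset\Omega\setminus\Sigma$ and $e\cdot\nabla w\geq2a$ on this disc. For $x\in B_R(x_0)$ set
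\[
r_j:=4^{-j}R,\qquad m_j:=m(x,r_j),\qquad h_j:=h_{B_{r_j}(x)}.
\]
All estimates below are uniform in $x$ and $j$. We have $m_0=o(\rho)$. So the harmonic functions $h_0/\rho-w$ tend to zero in $L^1(B_R(x))$, and hence in $C^1(B_{R/2}(x))$. By the definition of $h_j$,
\begin{equation}\label{hj}
|\nabla h_j-\nabla h_0|\leq C\sum_{i<j}\frac{m_i}{r_i}\qquad\text{in }B_{r_j/2}(x).
\end{equation}
Let $A\geq4$ be a large constant. Suppose that $r_j\geq A/\rho$ and that $m_i\leq16^{-i}m_0$ for all $i\leq j$. Then $\sum_{i\leq j}m_i/r_i=o(\rho)$, and \eqref{hj} gives $e\cdot\nabla(\log V+h_j)\geq a\rho$ in $B_{r_j/2}(x)$. We apply \eqref{Poh} with $B=B_{r_j}(x)$ and $X(y)=\chi(4|y-x|/r_j)\,e$, and obtain $a\rho\,m_{j+1}\leq C(m_j^2+m_j)/r_j$. Thus
\[
m_{j+1}\leq\frac Ca\Big(\frac{m_j}{\rho\,r_j}+\frac1A\Big)m_j\leq\frac{m_j}{16},
\]
provided that $A$ and then $k$ are large. By induction, $m_j\leq(r_j/R)^2\rho$ up to and including the first $j$ with $r_j<A/\rho$. This radius is at least $1/\rho$, so $m(x,1/\rho)\leq C/\rho\to0$.

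Since $s\leq1/\rho$, Lemma \ref{peak} shows that $S_k\cap B_R(x_0)=\emptyset$ for large $k$. Recall that $w<\max w$ outside $\Sigma$. By \eqref{off} and $\tau\leq1$, it follows that $u_k\leq L$ in $B_{R/2}(x_0)$. Hence $\Delta w_k\to0$ uniformly there, and $w_k\to w$ in $C^1$ near $x_0$. The rest of (i) is contained in Propositions \ref{limit} and \ref{structure}.
\end{proof}

\subsection{Quantization below the threshold ($\tau<1$)}

\begin{proof}[Proof of Theorem \ref{thmA}(iii)]
Let $y_1,\dots,y_n$, with $n=n_k\geq0$, be a maximal family of points of $S_k$ at mutual distances larger than $2s$. These distances are in fact at least $r_*^2/2$. Otherwise, by Lemma \ref{peak}, a disc of radius $r_*^2$ centred in $K$ would carry mass $16\pi-o(1)$, against \eqref{upper}. The same lemma gives $n\leq\rho\leq CL$.

Points outside $D:=\bigcup_jB_{3s}(y_j)$ have distance at least $s$ from $S_k$. By \eqref{off} they satisfy $u_k\leq\tau L+o(L)$, whence
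\[
\nu(\Omega\setminus D)\leq C\lambda^{(1-\tau)/2}.
\]
We now use \eqref{star} at $y_j$, with $r=3s$ and $R=r_*^2/4$. The annulus $B_R(y_j)\setminus B_r(y_j)$ does not meet $D$, and $m(y_j,3s)\geq4\pi$. Therefore
\[
|m(y_j,3s)-8\pi|\leq C\big(\lambda^{(1-\tau)/2}+s\,r_*^{-2}\big).
\]
Summing over $j$, we conclude that
\[
|\rho_k-8\pi n_k|\leq CL\big(e^{-(1-\tau)L/2}+L^{2/\alpha}e^{-\sqrt L}\big)\to0 .\qedhere
\]
\end{proof}

\subsection{The height of the solutions}

\begin{proof}[Proof of Theorem \ref{thmA}(iv)]
Let $x_k\to x_\infty$ be maximum points and let $M_k:=u_k(x_k)-L$. Since $\rho\leq Ce^{M_k}$, we have $M_k>0$. By (i) and (ii), $u_k<L$ near any point of $\Ob\setminus(\Sigma\cup Z)$ for large $k$. Hence $x_\infty\in\Sigma\cup Z$.

By \eqref{twosided}, $M_k\leq L-\rho w(x_\infty)+o(L)$. On the other hand, \eqref{upper} gives $m(x_k,t)\leq\min\{Ce^{M_k}t^2,8\pi+o(1)\}$ for $t\leq s$. So \eqref{mean} and \eqref{avg} yield
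\[
L+M_k\leq\rho\,w(x_\infty)+(2+o(1))M_k+o(L),
\]
which is the opposite inequality.
\end{proof}

\section{Existence of maximal solutions}\label{S5}

Throughout this section $g\geq1$ and $\varrho_n:=8\pi n+4\pi$.

\subsection{Solutions for every small $\lambda$}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix $\lambda^*>0$. The solutions of \eqref{P} with $\lambda\geq\lambda^*$ have bounded mass, by Theorem \ref{thmA}. Testing with the first eigenfunction shows that $\lambda$ is bounded as well. By \eqref{bdry}, Lemma \ref{known}(b) and elliptic estimates, these solutions form a compact set, contained in an open ball $\mathcal U$ of $C^1_0(\Ob)$. In particular $\bar\rho(\lambda)$ is attained whenever a solution exists. The upper bound for $\bar\rho$ follows from Theorem \ref{thmA}(ii) and \eqref{chain}.

Let $\eps\in(0,c_-)$ and let $n^*$ be the largest integer with $\varrho_{n^*}\leq(c_--\eps)\log\frac1{\lambda^*}$. We claim that, if $\lambda^*$ is small, every solution with mass $\varrho_n$, $n\leq n^*$, has $\lambda>\lambda^*$. If not, there are solutions with
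\[
\lambda_k\to0,\qquad\rho_k\in4\pi+8\pi\N,\qquad\rho_k\leq(c_--\eps)L_k .
\]
By the compactness in Lemma \ref{MF}(a), $\rho_k\to\infty$. Then \eqref{chain} gives $\tau\leq1-\eps/c_-$, and Theorem \ref{thmA}(iii) is contradicted.

Now set
\[
\mathcal O_\rho:=\Big\{u\in\mathcal U\,\Big|\,\lambda^*\int_\Omega Ve^u<\rho\Big\},\qquad\mathcal D(\rho):=\deg(T_\rho,\mathcal O_\rho,0).
\]
A zero of $T_\rho$ on $\partial\mathcal O_\rho$ is a solution with parameter $\lambda^*$ and mass $\rho$. By the general homotopy invariance of the degree, $\mathcal D$ is defined and constant on each compact interval of $(0,\infty)$ which contains the mass of no such solution. By the claim and Lemma \ref{MF}(a),
\[
\mathcal D(\varrho_n)=\binom{n+g-1}n\geq1\qquad\text{for }n\leq n^*,
\]
whereas $\mathcal D(\rho)=0$ for large $\rho$. So some solution with parameter $\lambda^*$ has mass larger than $\varrho_{n^*}$, and this proves the lower bound. If $g\geq2$, the binomial coefficients are strictly increasing in $n$. Then each of the intervals $(\varrho_{n-1},\varrho_n)$, $1\leq n\leq n^*$, contains the mass of a solution.
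\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
On the round annulus $\omega_{\{1\}}=\pm(1-2\log|z|/\log R)$, so $c_-=c$. Cutting along $|z|=\sqrt R$ gives $c_+\leq c$. Thus all the inequalities in \eqref{chain} are equalities, and $H/c$ is the only profile. For it $Z=\emptyset$ and $\Sigma=\{H=1\}$. Everything except the uniform convergence now follows from Theorems \ref{thmA} and \ref{thmB}. If $\rho/L\to c$, then \eqref{twosided} reads $H-o(1)\leq u/L\leq2-H+o(1)$. We use this near $\Sigma$, and Theorem \ref{thmA}(i) away from $\Sigma$.
\end{proof}

\subsection{Solutions with an explicit profile}

\begin{lem}\label{level}
Let $u_n$ minimise $J_{\varrho_n}$ among its critical points. Then
\[
\limsup_{n\to\infty}\varrho_n^{-2}J_{\varrho_n}(u_n)\leq-\frac1{2c_-}.
\]
\end{lem}

\begin{proof}
The minimiser exists by Lemma \ref{MF}(a). Fix $n\geq1$ and write $\rho=\varrho_n$, $J=J_\rho$. Choose $I$ with $c_I=c_-$. By Proposition \ref{structure} applied to $H_I/c_I$, the set $\{H_I=1\}$ contains a Jordan curve $\gamma:S^1\to\Omega$ with winding number $1$ around a point $p\notin\Ob$. For a probability measure $\sigma$ on $\Ob$ let
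\[
\Psi(\sigma):=\Big(\int\theta^j\,d\sigma\Big)_{1\leq j\leq n}\in\CC^n,\qquad\theta(x):=\frac{x-p}{|x-p|}\in S^1\subset\CC .
\]

\emph{Step 1: an essential map.} If $\sigma$ is supported in $\{x_1,\dots,x_n\}$, then $\Psi(\sigma)\neq0$. Indeed, the function $\prod_i(1-\overline{\theta(x_i)}\,\theta)$ vanishes on the support of $\sigma$, while its integral would be $1$ if $\Psi(\sigma)=0$.

Let $\mathcal B_n$ be the compact space of probability measures on $S^1$ supported in at most $n$ points. By Carath\'eodory's theorem \cite[\S4.1]{GS}, every nonzero vector of $\CC^n$ is the vector of the first $n$ moments of exactly one positive measure on $S^1$ supported in at most $n$ points. So the normalised moment map is a homeomorphism from $\mathcal B_n$ onto $S^{2n-1}$. Since $\theta\circ\gamma$ is homotopic to the identity, the map
\begin{equation}\label{essential}
\mathcal B_n\ni\kappa\longmapsto\Psi(\gamma_*\kappa)\in\CC^n\setminus\{0\}
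\end{equation}
is not null-homotopic.

\emph{Step 2: test functions.} For a bounded probability density $f$ on $\Omega$ let $E(f):=\int fGf=\int|\nabla Gf|^2$. By Jensen's inequality, $\log\int Ve^u\geq\int uf+\log(\min V/\|f\|_\infty)$. Therefore
\begin{equation}\label{dual}
J(\rho\,Gf)\leq-\frac{\rho^2}2E(f)+\rho\log\frac{\|f\|_\infty}{\min V}.
\end{equation}
Fix $\eta\in(0,1)$, and choose $\eps_0>0$, independent of $n$, such that the closed $\eps_0$-neighbourhood $\mathcal N$ of $\gamma$ lies in $\{H_I\geq1-\eta\}$. If $f$ is supported in $\mathcal N$, then
\[
1-\eta\leq\int H_If=\int\nabla H_I\cdot\nabla Gf\leq\big(c_-E(f)\big)^{1/2}.
\]
Let $\mathcal C$ be the convex set of probability densities supported in $\mathcal N$ and bounded by $1/(\pi\eps_0^2)$. By \eqref{dual}, for $f\in\mathcal C$ we have
\[
J(\rho\,Gf)\leq b:=-\frac{(1-\eta)^2\rho^2}{2c_-}+\rho\log\frac1{\pi\eps_0^2\min V}.
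\]
For $\kappa\in\mathcal B_n$ with $\gamma_*\kappa=\sum_{i=1}^nt_i\delta_{x_i}$, and for $0<\eps\leq\eps_0$, define
\[
f_{\kappa,\eps}:=\frac1{\pi\eps^2}\sum_it_i\,\mathbf 1_{B_\eps(x_i)},\qquad U_{\kappa,\eps}:=\rho\,Gf_{\kappa,\eps}.
\]
The function $U_{\kappa,\eps}\in H^1_0(\Omega)$ depends continuously on $(\kappa,\eps)$. By superharmonicity, the mean of $G$ over $B_\eps(x_i)\times B_\eps(x_j)$ is nonincreasing in $\eps$. For $i=j$ it equals $\frac1{2\pi}\log\frac1\eps$ plus a term independent of $\eps$. Since $\sum_it_i^2\geq1/n$, we get $E(f_{\kappa,\eps})\geq E(f_{\kappa,\eps_0})+\frac1{2\pi n}\log\frac{\eps_0}\eps$. As $\frac\rho{4\pi n}-2=\frac1n$, inequality \eqref{dual} gives
\begin{equation}\label{test}
J(U_{\kappa,\eps})\leq b-\frac\rho n\log\frac{\eps_0}\eps .
\end{equation}
In particular, the map $\kappa\mapsto U_{\kappa,\eps}$ is null-homotopic in $\{J\leq b\}$: we first increase $\eps$ to $\eps_0$ and then contract $\mathcal C$ to a point.

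\emph{Step 3: for small $\eps$, the map $\kappa\mapsto\Psi(\sigma[U_{\kappa,\eps}])$ is homotopic to \eqref{essential} in $\CC^n\setminus\{0\}$.} It is enough to show that $\Psi$ does not vanish on the segment joining $\gamma_*\kappa$ to $\sigma[U_{\kappa,\eps}]$. Suppose this fails along sequences $\kappa_j$ and $\eps_j\to0$. We may assume that the $n$ points defining $\gamma_*\kappa_j$ converge to $x_1,\dots,x_n$. The functions $U_{\kappa_j,\eps_j}$ are bounded away from these points, while $\int Ve^{U_{\kappa_j,\eps_j}}\to\infty$ by \eqref{test}. In the limit we find a probability measure supported in $\{x_1,\dots,x_n\}$ at which $\Psi$ vanishes, against Step 1.

\emph{Step 4: conclusion.} By Lemma \ref{MF}(b) and Step 1, there is $a<b$ such that $\Psi(\sigma[u])\neq0$ on $\{J\leq a\}$. By \eqref{test}, this sublevel contains all the $U_{\kappa,\eps}$ if $\eps$ is small. Suppose that $J$ has no critical value in $[a,b]$. Then, by Lemma \ref{MF}(c) and Step 2, the map $\kappa\mapsto U_{\kappa,\eps}$ is null-homotopic in $\{J\leq a\}$. This contradicts Steps 1 and 3. Hence $J(u_n)\leq b$, and we let $n\to\infty$ and then $\eta\to0$.
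\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We apply Theorem \ref{thmA} to the solutions $u_n$ of Lemma \ref{level}. Let $w$ be the resulting profile and $M:=\max w$. Since $\dist(\varrho_n,8\pi\N)=4\pi$, we must have $\tau=1$, that is, $L_n/\varrho_n\to M$. Moreover $\log\int Ve^{u_n}=L_n+\log\varrho_n$. By Lemma \ref{level}, lower semicontinuity and \eqref{chain},
\[
-\frac1{2c_-}\geq\limsup_{n\to\infty}\frac12\int_\Omega\frac{|\nabla u_n|^2}{\varrho_n^2}-M\geq\frac12\int_\Omega|\nabla w|^2-M\geq\frac{c_-}2M^2-M\geq-\frac1{2c_-}.
\]
So equality holds throughout. Thus $u_n/\varrho_n\to w$ in $H^1_0(\Omega)$ and $M=1/c_-$. By Proposition \ref{constants}, $w=H_I/c_-$ for some $I$ with $c_I=c_-$. The $C^1$ convergence follows from Theorem \ref{thmA}(i).
\end{proof}

\section{Generalization to other nonlinearities}\label{S6}

The concentration on curves and the logarithmic bound for the mass do not depend on the exact form of the nonlinearity. They hold for the growths which are called critical in \cite{R}.

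\begin{thm}
Let $f\in C^1([0,\infty))$ be positive, with $f'(t)/f(t)\to\beta\in(0,\infty)$ as $t\to\infty$. Let $u_k$ solve $-\Delta u_k=\lambda_kVf(u_k)$ in $\Omega$, $u_k=0$ on $\dO$, with $\lambda_k>0$ and $\rho_k:=\lambda_k\int_\Omega Vf(u_k)\to+\infty$. Then $g\geq1$, $\lambda_k\to0$ and $\limsup_k\rho_k/L_k\leq c_+/\beta$. Along a subsequence, $u_k/\rho_k$ converges to a profile in $W^{1,p}_0(\Omega)$ for $p<2$.
\end{thm}

\begin{proof}
The assumptions imply that, for $0\leq t'\leq t$ and $\eps\in(0,\beta)$,
\[
f(t')\leq Cf(t),\qquad F(t):=\int_0^tf\leq Cf(t),\qquad f(t)\geq c_\eps e^{(\beta-\eps)t}.
\]
We repeat the proof of Proposition \ref{limit}. By the first inequality and Lemma \ref{boundary}, $\lambda_kf(u_k)\leq C\rho_k$ in $\Omega_\delta$, which replaces \eqref{bdry}. We now take
\[
P_k:=\lambda_kVF(u_k),\qquad Q_k:=(GP_k)_{zz}-\tfrac12(u_k)_z^2 .
\]
Then $(Q_k)_{\bar z}=-\frac14(P_k)_z+\frac14\lambda_kVf(u_k)(u_k)_z$, which is again \eqref{dbar}, and $\|P_k\|_{L^1}\leq C\rho_k$ by the second inequality. The convergence to a profile $w$ follows as before. The third inequality, inserted in Jensen's inequality, gives $\liminf L_k/\rho_k\geq\beta\max w$. Since this applies to every subsequence, we conclude by Propositions \ref{structure} and \ref{constants}.
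\end{proof}

\end{document}
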